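# Mean pseudoconvexity and the cost of unique continuation for waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Continuing a wave of frequency $\lambda$ across a timelike hypersurface costs at most $e^{C\lambda}$. We show that the sign of an averaged curvature decides whether this cost is really paid. For a stationary hypersurface it is the mean curvature. If it is negative, the cost is exponential for every bounded potential. If it is positive, the cost is polynomial for almost every time-independent Gaussian potential of any prescribed finite smoothness, even when Hörmander's pseudoconvexity condition fails. We deduce almost sure Hölder stability when the unobserved region is mean convex and contains no closed minimal hypersurface. We also prove, without analyticity, that the logarithmic estimates of Laurent–Léautaud and Filippas are optimal in an explicit range of times.

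**Keywords.** Unique continuation, Carleman estimate, wave equation, random potential, mean curvature, interface.

## 1. Introduction

In a stationary medium, a wave observed on an open set $\omega$ for long enough is determined everywhere [Rob, Tat]. The quantitative form of this property is the estimate

$$\|(u,\partial_tu)_{|t=0}\|_{L^2\times H^{-1}}\le Ce^{C\mu}\|u\|_{L^2((0,T)\times\omega)}+\frac C\mu\|(u,\partial_tu)_{|t=0}\|_{H^1\times L^2},\qquad \mu\ge1. \tag{1.1}$$

It holds when $T>2\mathcal L$, where $\mathcal L$ is the largest distance to $\omega$. Laurent and Léautaud [LL] proved it for smooth metrics (see also [BKL, FO]), and Filippas [Fil] for a coefficient that jumps across an arbitrary smooth interface. The factor $e^{C\mu}$ is the cost of approximate control and the source of logarithmic stability in inverse problems. We ask when it is necessary.

Better estimates are known under the geometric control condition [BLR] and across strongly pseudoconvex hypersurfaces [Hör, BOPZ]. With interfaces they are known under convexity or multiplier assumptions [BMO, EIMO]. These hypotheses concern every ray. For $C^\infty$ coefficients this cannot be avoided, since one unobserved ray carries a Gaussian beam [Ral].

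In the other direction, Lebeau [Leb] showed that such a ray forces an exponential cost when the geometry is analytic. Koch, Rüland and Salo [KRS] obtained instability for analytic and Gevrey coefficients. These arguments use the regularity in an essential way.

We prove that at finite smoothness the local criterion is an average over rays. Our potentials are random but do not depend on time. Uniqueness phenomena caused by noise in time are studied in [LuL].

### 1.1. Setting and main results

Let $(\mathcal M,g)$ be a compact connected Riemannian manifold of dimension $n\ge2$, possibly with boundary. Let $S$ be either empty or a smooth closed interior hypersurface separating two regions $\Omega_\pm$. Let $c>0$ be smooth up to the boundary on each side. We consider

$$P=\partial_t^2-\operatorname{div}_g(c\nabla_g)+V(x),\qquad V\in L^\infty(\mathcal M;\mathbb R),$$

with Dirichlet conditions on $\partial\mathcal M$, and with $u$ and $c\,\partial_\nu u$ continuous across $S$. Put $\mathcal M_0=\mathcal M\setminus(S\cup\partial\mathcal M)$. Lengths, areas, volumes and curvatures refer to the metric $g/c$.

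A *ray* is a curve $t\mapsto(t,x(t))$, where $x(t)$ is a unit speed geodesic. We write $\dot\phi(z,\theta)$ and $\ddot\phi(z,\theta)$ for the first two derivatives of a function $\phi$ along the ray through $z=(t,x)$ with direction $\theta$. We call $\phi$ *timelike* at $z$ if $|\partial_t\phi|<|d_x\phi|$. Then $0$ is a regular value of $\theta\mapsto\dot\phi$, and we set

$$\mathcal H_\phi(z)=\int\ddot\phi(z,\theta)\,\delta_0(\dot\phi(z,\theta))\,d\theta .$$

Here $\delta_0$ is the Dirac mass and $d\theta$ is the normalized measure on directions.

**Definition.** A function $\phi$ is *mean pseudoconvex* at $z$ if it is timelike there and $\mathcal H_\phi(z)>0$.

Hörmander's condition requires $\ddot\phi>0$ for all tangent rays. If $\phi$ does not depend on $t$, his condition is strict convexity of the level set, whereas ours is positivity of its mean curvature.

Fix $s>n/2$. "Almost every $V$" refers to the Gaussian field

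$$V=\sum_j\mathsf g_j(1+\nu_j)^{-s/2}e_j .$$

Here $(\nu_j,e_j)$ are the Laplace eigenpairs of a closed manifold containing $\mathcal M$, and the $\mathsf g_j$ are independent standard Gaussians. Almost surely $V\in C^\kappa$ for all $\kappa<s-n/2$. Nothing below changes if $V$ is multiplied by a small positive constant.

Finally, let $M_\lambda=\varrho(i\partial_t/\lambda)$, where $\varrho\in C_0^\infty((1/2,4))$ equals $1$ near $[1,2]$.

**Theorem 1.1 (Local dichotomy).** *Let $O\subset\mathbb R\times\mathcal M_0$ be open, $\phi\in C^\infty(O)$ and $O_+=\{\phi>0\}$. Let $F\subset O$ be compact, and set*

$$\mathcal D(u)=\|u\|_{L^2(O_+\setminus F)}+\|Pu\|_{L^2(O_+)}.$$

*(a) The following holds for almost every $V$, with an exceptional set independent of $O,\phi,F$. Suppose that $\phi$ is mean pseudoconvex on $F\cap O_+$. Then for every compact $K\subset O_+$ and every $k$ there are $N,\lambda_0$ such that*

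$$\|M_\lambda u\|_{L^2(K)}\le\lambda^N\mathcal D(u)+\lambda^{-k}\|u\|_{L^2(\mathbb R\times\mathcal M)}$$

*for all $\lambda\ge\lambda_0$ and all $u\in L^2(\mathbb R\times\mathcal M)$.*

*(b) Suppose that $\phi$ is timelike with $\mathcal H_\phi<0$ at some point of $\{\phi=0\}\cap\operatorname{int}F$. Then for every $V\in L^\infty$ there are a compact $K\subset O_+$, a constant $c_0>0$ and, for all large $\lambda$, functions $u_\lambda$ such that*

$$\|u_\lambda\|_{L^2}=1,\qquad\|M_\lambda u_\lambda\|_{L^2(K)}\ge c_0,\qquad\mathcal D(u_\lambda)\le e^{-c_0\lambda}.$$

Take for $F$ a small ball around a timelike point of $\{\phi=0\}$. The theorem then decides between polynomial and exponential cost unless $\mathcal H_\phi$ vanishes at that point. For $V\in C^\infty$, part (a) is false as soon as one tangent ray has $\ddot\phi<0$.

Part (a) includes continuation across a mean pseudoconvex hypersurface $\{\phi_0=0\}$ at a point $z_0$. Take $O=B(z_0,2R)$, $\phi=\phi_0+\epsilon(R^2-|z-z_0|^2)$ and $F=\{\phi_0\le0\}\cap\overline B(z_0,R)$, with $\epsilon,R$ small.

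Our global positive result allows trapped geodesics and only excludes trapped minimal hypersurfaces. As usual, these may have a singular set of dimension at most $n-8$.

**Theorem 1.2 (Polynomial cost).** *Let $\partial\mathcal M=S=\emptyset$ and let $\omega\neq\emptyset$ be open. Suppose that $\mathcal M\setminus\omega$ has smooth strictly mean convex boundary and contains no closed minimal hypersurface. Then there is $T>0$ such that, for almost every $V$, estimate (1.1) holds with $e^{C\mu}$ replaced by $\mu^N$ for some $N$.*

For example, if $n\ge3$, the set $\mathcal M\setminus\omega$ can be a thin tube around any simple closed geodesic, even a stable one. In that case the conclusion fails for every $V\in C^\infty$ and every $T$.

For the global lower bound we return to the general setting. For a compact set $K\subset\mathbb R\times\mathcal M$, define

$$\operatorname{Cap}K=\inf_\psi\int_{\mathbb R\times\mathcal M}\int(\dot\psi)_+\,d\theta\,dt\,d\mathrm{vol}.$$

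The infimum is over smooth compactly supported $\psi:\mathbb R\times\mathcal M\to[0,1]$ equal to $1$ on $K$. Put $b_n=\int(\theta_1)_+d\theta$.

**Theorem 1.3 (Exponential cost).** *Let $V\in L^\infty$ and suppose that $\operatorname{Cap}([0,T]\times\overline\omega)<\operatorname{vol}\mathcal M$. There is $c_0>0$ such that, for all large $\lambda$, some solution of $Pu=0$ with frequencies in $[\lambda,2\lambda]$ satisfies*

$$\|u(0)\|_{L^2}=1,\qquad\|u\|_{H^1((0,T)\times\omega)}\le e^{-c_0\lambda}.$$

*The hypothesis holds if*

$$b_nT\operatorname{area}(\partial A)<\operatorname{vol}A \tag{1.2}$$

*for some open set $A$ with $\overline A\cap\overline\omega=\emptyset$ whose relative boundary is a smooth compact hypersurface in $\mathcal M_0$.*

Thus $e^{C\mu}$ cannot be replaced by $e^{o(\mu)}$ in (1.1) in either of the following cases.

- The set $\omega$ is a small ball of radius $r$ centered in $\mathcal M_0$, and $2\mathcal L<T\le c_0r^{1-n}$.
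- We have $\overline\omega\subset\Omega_+$, the coefficient in $\Omega_-$ is multiplied by $\epsilon^2$, and $2\mathcal L<T\le c_0\epsilon^{-n}$. Here $A$ is a small neighborhood of $\overline{\Omega_-}$.

In the second case $\mathcal L=O(\epsilon^{-1})$. The estimate of [Fil] is therefore optimal for every smooth interface once the contrast is large.

Theorem 1.1(a) is a high frequency statement away from $S\cup\partial\mathcal M$, and we remove its smoothing remainder only in Theorem 1.2. We do not claim that the global hypotheses of Theorems 1.2 and 1.3 are necessary.

### 1.2. Strategy and organization

**The Carleman estimate.** Along a ray, the operator conjugated by $e^{\tau\psi}$ behaves like $\partial_t-\tau\dot\psi$. A tangency with $\ddot\psi<0$ gives an element of its kernel, and a tangency with $\ddot\psi>0$ gives an element of its cokernel. The potential scatters the first space into the second. Mean pseudoconvexity says that this scattering matrix has more rows than columns, and we show that it is almost surely bounded below.

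Coupling kernel and cokernel by a small random perturbation is an idea of Hager and Sjöstrand [HS] in spectral theory. Our matrix has strongly dependent entries. We balance it by Sinkhorn's scaling [Sin] and apply a theorem of Bandeira, Boedihardjo and van Handel [BBvH], recalled in the appendix. The estimate is stated in Section 2, proved in Section 3 and used in Section 4.

**The lower bounds.** In Section 5 we bound the number of modes that are not exponentially small on a set by its capacity. To do so we differentiate a weighted Gram determinant, as in the volume estimates of [CFT].

### 1.3. Notation

We use the semiclassical calculus of [Zw], including Egorov's theorem and the sharp Gårding inequality. The left quantization is $\operatorname{Op}$, and $S_\delta$ is the class of symbols with $|\partial^\alpha b|\le C_\alpha h^{-\delta|\alpha|}$.

The symbol $h^{m-}$ means $h^{m-C\delta}$, with $C$ depending only on $n$. We fix $\delta>0$ so small that $C\delta<1/10$ at each occurrence and that $\kappa:=s-n/2-\delta$ is positive. Unlabelled norms are $L^2$ norms or operator norms on $L^2$.

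## 2. The Carleman estimate

### 2.1. Local setting and statement

We take coordinates centered at a point of $\mathbb R\times\mathcal M_0$, with $g/c$ Euclidean at the origin. Write $B_r=\{|z|<r\}$, and let $|\xi|_x$ be the dual norm.

After conjugation by a positive function of $x$ we have $P=P_0+V$, where $P_0=\partial_t^2+L$ and $L$ is a smooth self-adjoint operator with principal symbol $|\xi|_x^2$. We extend $L$ to $\mathbb R^n$, with metric close to Euclidean and coefficients constant at infinity. We also cut off $V$ away from the origin. Its covariance is then a classical pseudodifferential operator of order $-2s$. The principal symbol $\gamma(x,\xi)$ is even in $\xi$ and positive at $x=0$.

Put $E=ih\partial_t$. A sequence of pairs $(h,u)$ is *admissible* if $1/h$ is an integer tending to infinity, $u\in H^1$ is supported in $B_r$, $Pu\in L^2$, and

$$\|u\|=O(1),\qquad\|\langle E\rangle\mathbf 1_{\{|E-1|>h^\delta\}}u\|=O(h^\infty).$$

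**Theorem 2.1.** *Let $\psi_0$ be a quadratic polynomial that is mean pseudoconvex at $0$. There are $r>0$ and a neighborhood $\mathcal N$ of $\psi_0$ among quadratic polynomials such that, for each $\psi\in\mathcal N$, the following holds almost surely. For every integer $N\ge1$ and $\tau=N|\log h|$, every admissible sequence satisfies*

$$h^{s-\frac{n-1}2}\|e^{\tau\psi}u\|\le C\|e^{\tau\psi}Pu\|+O(h^\infty).$$

The essential point is that the power of $h$ on the left does not depend on $N$.

### 2.2. Two facts from semiclassical calculus

We cut off $\psi$ outside a fixed ball. Let $\Lambda=f_1(h^2L)$ and $J=f_2(h^2L)$. Here $f_1\in C_0^\infty$ is real and equals the square root on $[1/16,16]$, while $f_2\in C_0^\infty((1/9,9))$ equals $1$ on $[1/4,4]$. Set

$$U(t)=e^{-it\Lambda/h},\qquad U_\tau(t,t')=e^{\tau\psi(t)}U(t-t')e^{-\tau\psi(t')}.$$

Let $\Psi(t,t',x,\xi)$ be the increment of $\psi$ from time $t$ to time $t'$ along the ray that passes through $(x,\xi)$ at time $t$.

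**The weighted propagator.** If $b\in S_\delta$ has compact support in $\{2/3<|\xi|_x<3/2\}$, then

$$\operatorname{Op}(b)U_\tau(t,t')=\operatorname{Op}\big((b+b_1)e^{-\tau\Psi}\big)U(t-t')+O(h^\infty), \tag{2.1}$$

where $b_1\in h^{1-}S_\delta$ and $\operatorname{supp}b_1\subset\operatorname{supp}b$.

Indeed, a fixed power of $h$ times $e^{\pm\tau\psi}$ belongs to $S_\delta$. Egorov's theorem and the composition formula can therefore be expanded to any order. The term of order $j$ is $h^je^{-\tau\Psi}$, times at most $2j$ derivatives of $b$, times a polynomial in $\tau$.

**Ray operators.** A *ray operator* is, up to $O(h^\infty)$, an operator of the form

$$v\mapsto\int\operatorname{Op}(p(t,t'))U(t-t')v(t')\,dt',$$

where $p\in\tau^CS_\delta$ in all variables and has compact support near $|\xi|_x=1$.

Conjugation by $U(t)$ turns it into a pseudodifferential operator with values in operators on $L^2(\mathbb R_t)$. Its principal symbol on a ray $(x(t),\xi(t))$ is the integral operator with kernel $p(t,t',x(t),\xi(t))$. Hence products and adjoints are ray operators, computed ray by ray up to $h^{1-}S_\delta$. Comparison with the anti-Wick quantization shows that the norm is at most the supremum of the norms on rays, plus $O(h^{1-})$.

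Applying powers of $E-\Lambda$ shows that ray operators are microlocalized on both sides in $|E-|\xi|_x|\le h^\delta$.

## 3. Proof of Theorem 2.1

Put $v=e^{\tau\psi}u$ and $f=e^{\tau\psi}Pu$. We omit remainders of size $O(h^\infty)(1+\|f\|)$. Cutoffs take values in $[0,1]$. We shrink $r$ and $\mathcal N$ finitely many times, independently of $N$ and $V$.

### 3.1. Good and bad directions

In this section $d\theta$ denotes surface measure on $\mathbb S^{n-1}$. Put $a(\theta)=\ddot\psi_0(0,\theta)$ and $d\ell=\delta_0(\dot\psi_0(0,\theta))\,d\theta$. The hypothesis reads $\int a_+d\ell>\int a_-d\ell$.

We can therefore choose cutoffs $\chi_\pm$ on the sphere with disjoint supports, such that $\chi_-=1$ near $\{a\le0\}$ and

$$\int\chi_+^2a\,d\ell>\int a_-\,d\ell .$$

We regard them as functions of $\xi/|\xi|$.

Let $A\ge2$, and let $\chi\in C_0^\infty((-A-1,A+1))$ equal $1$ on $[-A,A]$. Define

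$$\Theta_-(a)=\int\Big(\int\chi(\sigma)e^{2y\sigma+a\sigma^2}d\sigma\Big)^{-1}dy,\qquad\Theta_+(a)=\sqrt{\frac a\pi}\int\chi(y)^2e^{-y^2/a}dy\quad(a>0).$$

By dominated convergence and Gaussian integration, $\Theta_\pm(a)\to a_\pm$ as $A\to\infty$. For large $A$ and small $\epsilon_0>0$, the measures

$$\nu_+=\chi_+^2\Theta_+(a)\,d\ell,\qquad\nu_-=\chi_-^2\Theta_-(a)\,d\ell+\epsilon_0\,d\theta$$

therefore have mass ratio $\alpha:=|\nu_+|/|\nu_-|>1$.

Let $\Gamma(\theta,\theta')$ be smooth and positive, and equal to $\gamma(0,\theta-\theta')$ on $\operatorname{supp}\chi_-\times\operatorname{supp}\chi_+$. There are smooth positive functions $m_\pm$ such that

$$m_+(\theta')\int\Gamma(\theta,\theta')m_-(\theta)\,d\nu_-(\theta)=1,\qquad m_-(\theta)\int\Gamma(\theta,\theta')m_+(\theta')\,d\nu_+(\theta')=\alpha. \tag{3.1}$$

To see this, start from a continuous $m_-\ge0$ with $\int m_-d\nu_-=1$. Define $m_+$ by the first equation. Define a new $m_-$ by the second, choosing the constant on the right to preserve the normalization. This map is continuous and its range is bounded in $C^1$, so Schauder's theorem gives a fixed point. Integrating the two equations shows that the constant is $\alpha$.

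Extend $m_\pm$ to smooth positive functions on $\mathbb R^n$, homogeneous of degree $0$ for $|\xi|\ge1/2$. The operators $W_\pm=m_\pm(hD_x)^{1/2}$ and their inverses are uniformly bounded.

### 3.2. Microlocal estimate in the good region

Let $e\in C_0^\infty((1/2,2))$ equal $1$ near $1$. Then $\mathcal R=Je(E)(\Lambda+E)^{-1}$ is a pseudodifferential operator in $(t,x)$, and so is $\mathcal R_\tau=e^{\tau\psi}\mathcal Re^{-\tau\psi}$. Since $h^2JP_0=(\Lambda+E)(\Lambda-E)J$, admissibility gives

$$(\partial_t+i\Lambda/h)Ju=ih\mathcal R(Pu-Vu).$$

Hence $\tilde v=e^{\tau\psi}Ju$ satisfies

$$\tilde v(t)=U_\tau(t,t')\tilde v(t')+ih\int_{t'}^tU_\tau(t,t'')\big[\mathcal R_\tau(f-Vv)\big](t'')\,dt''. \tag{3.2}$$

Microlocally in $2/3<|\xi|_x<3/2$ we have $\tilde v=v$.

Fix $\zeta\in C_0^\infty(B_{2r})$ equal to $1$ near $\overline B_r$, and put

$$\mathcal G=\{\xi:\ ||\xi|-1|<1/4,\ a(\xi/|\xi|)>0\}.$$

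**Lemma 3.1.** *Let $b\in C_0^\infty(\mathcal G)$. If $r$ and $\mathcal N$ are small enough, then*

$$\|b(hD)v\|\le Ch^{1+\kappa}\|v\|+Ch\|f\|.$$

*Proof.* Choose $b',b''\in C_0^\infty(\mathcal G)$ with $b'=1$ near $\operatorname{supp}b$ and $b''=1$ near $\operatorname{supp}b'$. Write $\zeta b=b^++b^-$, where $b^\pm\in S_\delta$ and $\pm\dot\psi\ge-\tau^{-1/2}$ on $\operatorname{supp}b^\pm$.

For a time $4r$, the rays issued from these supports stay well inside $\{b'=1\}$ and satisfy $\ddot\psi\ge2c_0>0$. So for $0\le\pm(t''-t)\le4r$,

$$\tau\Psi(t,t'')\ge-\sqrt\tau|t''-t|+c_0\tau|t''-t|^2\ge-C.$$

Apply $\operatorname{Op}(b^\pm)$ to (3.2) with $t'=t\pm4r$, where $\tilde v(t')=0$. By (2.1) and the pseudolocality of $\mathcal R_\tau$,

$$\|b(hD)v\|\le Ch\big(\|b'(hD)Vv\|+\|f\|\big).$$

Only frequencies of $V$ larger than $c_0/h$ connect separated frequency sets. Therefore

$$\|b'(hD)V(1-b''(hD))\|\le Ch^\kappa\|V\|_{C^\kappa}. \tag{3.3}$$

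We obtain

$$\|b(hD)v\|\le Ch\|b''(hD)v\|+Ch^{1+\kappa}\|v\|+Ch\|f\|.$$

Repeating this $\lceil\kappa\rceil+1$ times proves the lemma. ∎

### 3.3. Reduction to a scattering operator

Let $w\in C_0^\infty((-5,5))$ equal $1$ on $[-4,4]$, and put

$$w_j=w\Big(\frac{|\xi|_x-1}{jh^\delta}\Big),\qquad j=1,2.$$

Let $\tilde\zeta\in C_0^\infty(B_{4r})$ equal $1$ on $B_{3r}$. Let $\vartheta\in C_0^\infty((-6r,6r))$ equal $1$ on $[-5r,5r]$. With $y=\sqrt\tau\,\dot\psi$, Taylor's formula gives, for bounded $\sigma$,

$$2\tau\Psi(t,t+\sigma/\sqrt\tau)=2y\sigma+\ddot\psi\,\sigma^2+O(\tau^{-1/2}). \tag{3.4}$$

**The kernel.** Let $\mathcal P$ be the ray operator with symbol

$$p=\zeta w_1\chi_-\frac{\chi(\sqrt\tau(t'-t))\,e^{\tau\Psi}}{I_-},\qquad I_-=\int\chi(\sqrt\tau(t'-t))\,e^{2\tau\Psi}dt'.$$

By (3.4) and $2A>A+1$, we have $|p|\le C\sqrt\tau$. Schur's test on each ray gives $\|\mathcal P\|\le C$.

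**The cokernel.** Define

$$(\mathcal Qv)(t)=\operatorname{Op}(q(t))\int\vartheta(t')U_\tau(t,t')v(t')\,dt',\qquad q=\frac{\tilde\zeta w_2\chi_+\chi(y)}{I_+},\qquad I_+=\int\vartheta(t')e^{-2\tau\Psi}dt'.$$

On $\operatorname{supp}q$ we have $e^{-\tau\Psi}\le Ce^{-c_0\tau(t-t')^2}$. So $\mathcal Q$ is a ray operator, by (2.1).

On a ray, write $\rho(t)=e^{-\tau\psi(t,x(t))}$. The kernel of $\mathcal Q$ is a cutoff supported in $\{\vartheta(t)=1\}$, multiplied by

$$\frac{\rho(t)\,\vartheta(t')\rho(t')}{\int\vartheta\rho^2}. \tag{3.5}$$

This has norm at most $1$. Since $m_+$ varies by $O(r)$ along the ray,

$$\|W_+\mathcal QW_+^{-1}\|\le1+O(r)+o(1). \tag{3.6}$$

**Lemma 3.2.** *We have*

$$\|v-\mathcal Pv\|\le Ch^{1-}(\|v\|+\|f\|),\qquad\|\mathcal QV\mathcal Pv\|\le Ch^{(1+\kappa)-}\|v\|+C\|f\|.$$

*Proof.* The function $v$ is localized in $|E-1|\le2h^\delta$. Where in addition $w_1\neq1$, the symbol of $e^{\tau\psi}h^2P_0e^{-\tau\psi}$ has modulus at least $c_0h^\delta\langle\xi\rangle^2$. An elliptic parametrix gives

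$$\|v-\operatorname{Op}(\zeta w_1)v\|\le Ch^{2-}(\|v\|+\|f\|).$$

Lemma 3.1 bounds $\operatorname{Op}(\zeta w_1(1-\chi_-))v$.

Next apply $\operatorname{Op}(pe^{\tau\Psi})$ to (3.2) and integrate in $t'$. The left side becomes $\operatorname{Op}(\zeta w_1\chi_-)v$. On time intervals of length $O(\tau^{-1/2})$ all exponential factors are at most $e^{C\sqrt\tau}\le h^{-\delta}$. By (2.1), the right side is thus $\mathcal Pv+O(h^{1-})(\|v\|+\|f\|)$. This proves the first estimate.

For the second, $U(-t)J$ solves the unperturbed wave equation and $u$ has compact support. Hence $\int U(-t)JP_0u\,dt=0$, which gives

$$\mathcal QVv=\mathcal Qf.$$

Choose $b\in C_0^\infty(\mathcal G)$ equal to $1$ near $\mathbb S^{n-1}\cap\operatorname{supp}\chi_+$ and vanishing near $\operatorname{supp}\chi_-$. Then $b(hD)\mathcal P=O(h^\infty)$, so

$$\mathcal QV\mathcal Pv=\mathcal Qf-\mathcal QVb(hD)v-\mathcal QV(1-b(hD))(v-\mathcal Pv).$$

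Lemma 3.1 bounds the second term. For the third, $\|\mathcal QV(1-b(hD))\|\le Ch^\kappa$ as in (3.3), and we use the first estimate. ∎

### 3.4. Covariance of the scattering operator

For small $r$, the operators $\mathcal P$ and $\mathcal Q$ live on separated sets of directions. Let $\beta\in C_0^\infty(\mathbb R^n\setminus0)$ be even and equal to $1$ near all differences of their frequencies. Then $V_h=\beta(hD)V$ satisfies $\mathcal Q(V-V_h)\mathcal P=O(h^\infty)\|V\|_\infty$. Put

$$\varsigma^2=(2\pi)^{1-n}h^{2s-n+1},\qquad X=\varsigma^{-1}W_+\mathcal QV_h\mathcal PW_-,\qquad\mathcal B=W_-^{-1}\mathcal PW_- .$$

For a Gaussian operator $X=\sum\mathsf g_jX_j$, let $\mathsf v(X)$ be the supremum of $\|\sum z_jX_j\|_{HS}$ over complex $(z_j)$ with $\sum|z_j|^2\le1$.

**Proposition 3.3.** *For every $\epsilon>0$, if $r$ and $\mathcal N$ are small enough, then as $h\to0$,*

$$(\alpha-\epsilon)\mathcal B^*\mathcal B-o(1)\le\mathbb EX^*X\le C,\qquad\mathbb EXX^*\le1+\epsilon,\qquad\mathsf v(X)^2\le C\tau^2h^{\delta/2}.$$

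*Proof.* Consider the ray operators $\mathcal K_-=\mathcal PW_-^2\mathcal P^*$ and $\mathcal K_+=\mathcal Q^*W_+^2\mathcal Q$. Let $k_\pm(z,\xi)\in\tau S_\delta$ be their symbols at $t=t'$.

**Step 1: the symbols.** We neglect errors $O(h^{1-})$. By (3.4) and $\chi^2\le\chi$,

$$0\le k_-\le(1+o(1))\,\chi_-^2m_-\sqrt\tau\,\Big(\int\chi(\sigma)e^{2y\sigma+\ddot\psi\sigma^2}d\sigma\Big)^{-1}.$$

By (3.5), $0\le k_+\le C\sqrt\tau e^{-c_0y^2}$. For $z\in B_{5r/2}$ and $w_2=1$, Laplace's method applied to (3.5) gives

$$k_+=\chi_+^2m_+\frac{\sqrt\tau}\pi e^{-y^2/\ddot\psi}\int\chi(y')^2e^{-y'^2/\ddot\psi}dy'+o(\sqrt\tau)\,e^{-c_0y^2}.$$

Now $0$ is a regular value of $\dot\psi$, and both expressions decay exponentially in $y=\sqrt\tau\dot\psi$. As measures on directions, the two right sides therefore converge, uniformly in $z$, to

$$\chi_\pm^2m_\pm\,\Theta_\pm(\ddot\psi)\,\delta_0(\dot\psi)\,d\theta. \tag{3.7}$$

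**Step 2: the Schwartz kernels.** Represent $U(t-t')$ by its WKB parametrix. Then $\mathcal K_\pm(z,z')$ is an oscillatory integral with amplitude in $\tau S_\delta$ and phase

$$(x-x')\cdot\xi-(t-t')|\xi|_x+O(|t-t'|^2).$$

For $|z-z'|\le h^{1-2\delta}$, it differs by $O(h^{(1-n)-})$ from

$$\mathcal K^0_\pm(z,z')=(2\pi h)^{-n}\int e^{i((x-x')\cdot\xi-(t-t')|\xi|_x)/h}\,k_\pm(z,\xi)\,d\xi .$$

Now let $|z-z'|>h^{1-2\delta}$. Integration by parts in $\xi$ shows that $\mathcal K_\pm$ is negligible unless $(x-x')/(t-t')$ is close to a direction in $\operatorname{supp}\chi_\pm$. In this range the product $\mathcal K_+\overline{\mathcal K_-}$ is therefore negligible, and each factor is negligible if $|t-t'|\ge2|x-x'|$. The same holds for $\mathcal K_\pm^0$.

**Step 3: second moments.** The covariance operator of $V_h$ has semiclassical symbol $h^{2s}(\beta^2\gamma+O(h))$. Its kernel $C_h(x,x')$ is $O(h^{2s-n}\langle(x-x')/h\rangle^{-\infty})$.

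The kernel of $\mathbb E[V_h\mathcal K_\pm V_h]$ is $C_h(x,x')\mathcal K_\pm(z,z')$. By Step 2, only $|z-z'|\le h^{1-2\delta}$ contributes. By Schur's test, replacing $\mathcal K_\pm$ by $\mathcal K_\pm^0$ and $C_h$ by its principal part costs $O(\varsigma^2h^{1-})$. Taking the Fourier transform in $z-z'$, we find

$$\mathbb E[V_h\mathcal K_\pm V_h]=\varsigma^2\big(\operatorname{Op}(\sigma_\pm)+O(h^{1-})\big),$$

where the quantization is in $(t,x)$ and

$$\sigma_\pm(z,E,\xi)=\int(\beta^2\gamma)(x,\xi-\xi')\,k_\pm(z,\xi')\,\delta_0(E-|\xi'|_x)\,d\xi' .$$

These symbols belong to $\tau S_\delta$, and they are bounded by Step 1.

Compare (3.7) with (3.1). For $r$ and $\mathcal N$ small, continuity gives two bounds:

- $\sigma_+\ge(\alpha-\epsilon)/m_-$ on an $h^\delta$-neighborhood of the microsupport of the range of $\mathcal P$. Here we use that $\tilde\zeta$ and $w_2$ equal $1$ there.
- $\sigma_-\le(1+\epsilon/2)/m_+$ near the microsupport of the range of $\mathcal Q^*$.

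On the other hand,

$$\mathbb EX^*X=W_-\mathcal P^*\operatorname{Op}(\sigma_+)\mathcal PW_-+o(1),\qquad\mathbb EXX^*=W_+\mathcal Q\operatorname{Op}(\sigma_-)\mathcal Q^*W_++o(1).$$

The first two assertions follow from the sharp Gårding inequality and (3.6).

**Step 4: the parameter $\mathsf v$.** Write $V_h=\sum\mathsf g_jY_j$, and let $Y=\sum z_jY_j$ with $\sum|z_j|^2\le1$. Then $\|Y\|^2\le Ch^{2s}$, and

$$\|W_+\mathcal QY\mathcal PW_-\|_{HS}^2=\iint\overline{Y(x)}\,\mathcal K_+(z,z')\overline{\mathcal K_-(z,z')}\,Y(x')\,dz\,dz'.$$

By Step 2 and Schur's test, we may replace $\mathcal K_\pm$ by $\mathcal K^0_\pm$ with an error $O(h^{(2-n)-})\|Y\|^2$. Integration in $t'$ then gives $(2\pi h)^{1-n}\int\langle\operatorname{Op}(j_t)Y,Y\rangle\,dt$, where

$$j_t(x,\eta)=\int k_+(z,\xi+\eta)\,\overline{k_-(z,\xi)}\,\delta_0(|\xi+\eta|_x-|\xi|_x)\,d\xi .$$

The directions of $\xi+\eta$ and $\xi$ are separated. So the gradient of the argument of $\delta_0$ is bounded below, and its zero set is a hyperplane. A hyperplane meets the shell $||\xi|_x-1|\le Ch^\delta$ in a set of area $O(h^{\delta/2})$. Hence $j_t\in\tau^2h^{\delta/2}S_\delta$.

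The squared Hilbert–Schmidt norm is thus at most $C\tau^2h^{\delta/2}h^{2s+1-n}$. Dividing by $\varsigma^2$ completes the proof. ∎

### 3.5. End of the proof

Choose $\epsilon$ with $\alpha-\epsilon>1+\epsilon$. The operators $\mathcal P$ and $\mathcal Q$ are microlocalized in a fixed compact subset of $T^*\mathbb R^{1+n}$. Up to $O(h^\infty)$, we may therefore replace $X$ by $\Pi X\Pi$, where $\Pi$ is a spectral projector of the harmonic oscillator of rank $O(h^{-n-1})$.

Proposition 3.3, Lemma A.1 and the Borel–Cantelli lemma show that almost surely, for all small $h\in1/\mathbb N$ and all $\varphi$,

$$\|\varphi\|\le C\big(\|X\varphi\|+\|\varphi-\mathcal B\varphi\|\big).$$

Take $\varphi=W_-^{-1}v$ and use Lemma 3.2:

$$\|v\|\le C\varsigma^{-1}\big(h^{(1+\kappa)-}\|v\|+\|f\|\big)+Ch^{1-}(\|v\|+\|f\|).$$

Since $\varsigma$ is a constant times $h^{\kappa+\delta+1/2}$, the terms in $\|v\|$ on the right are absorbed. There are countably many $N$, so Theorem 2.1 follows. ∎

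## 4. The quantitative estimates

### 4.1. A maximum principle and the local estimate

We say that a relatively closed set $Z$ *obeys the maximum principle* if, whenever a smooth function has a local maximum on $Z$ at a point $z\in Z$, it is not mean pseudoconvex at $z$. A quantity is *negligible* if it is $O(\lambda^{-\infty})$ along the sequence considered.

**Proposition 4.1.** *For almost every $V$ the following holds. Let $\lambda\to\infty$ along a sequence. Suppose that $u_\lambda$ is bounded in $L^2(\mathbb R\times\mathcal M)$ and that $Pu_\lambda$ is negligible in $L^2(O')$, for an open set $O'\subset\mathbb R\times\mathcal M_0$. Let $Z$ be the set of points of $O'$ that have no neighborhood on which $M_\lambda u_\lambda$ is negligible in $L^2$. Then $Z$ obeys the maximum principle.*

*Proof.* Fix a countable atlas. In each chart, consider the pairs consisting of a point and a quadratic polynomial that is mean pseudoconvex there. They are covered by countably many of the sets $B_r\times\mathcal N$ given by Theorem 2.1. We work on the almost sure event where that theorem holds for all polynomials with rational coefficients in these sets $\mathcal N$.

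Suppose that $\phi$ is mean pseudoconvex at $z_1\in Z$ and has a local maximum on $Z$ there, with $\phi(z_1)=0$. Subtract a small multiple of $|z-z_1|^2$ from its second order Taylor polynomial, and approximate the result by a rational polynomial. We obtain one of our weights $\psi$, a number $d>0$, and a cutoff $\zeta_1$ supported in $O'$ and in the ball where Theorem 2.1 applies, such that

- $\zeta_1=1$ and $\psi>-d$ on a neighborhood $B'$ of $z_1$;
- $\psi<-2d$ near $Z\cap\operatorname{supp}d\zeta_1$.

Use a smooth partition of unity in the time frequency to split $M_\lambda u_\lambda$ into $O(\lambda^\delta)$ pieces. Each piece has its frequencies within $j^{1-\delta}/2$ of an integer $j\asymp\lambda$. Let $u'$ be the piece with the largest norm on $B'$, and put $h=1/j$.

The convolution kernels involved decay rapidly at scale $\lambda^{\delta-1}$, and these convolutions commute with $P$. Hence $Pu'$ is locally negligible in $O'$, and $u'$ is locally negligible in $O'\setminus Z$. The equation $Lu'=Pu'-\partial_t^2u'-Vu'$ shows that $u'$ is $O(\lambda^2)$ in $H^1_{\rm loc}(O')$ and negligible in $H^1_{\rm loc}(O'\setminus Z)$.

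The sequence $\zeta_1u'$ is admissible, and Theorem 2.1 gives

$$h^{s-\frac{n-1}2}h^{Nd}\|u'\|_{L^2(B')}\le Ch^{2Nd-2}+O(h^\infty).$$

Since $N$ is arbitrary, $u'$ is negligible on $B'$. So is $M_\lambda u_\lambda$, which contradicts $z_1\in Z$. ∎

*Proof of Theorem 1.1(a).* Suppose that the estimate fails for some $K$ and $k$. Then there are $\lambda_i\to\infty$ and $u_i$ of norm $1$ with

$$\|M_{\lambda_i}u_i\|_{L^2(K)}>\lambda_i^{\,i}\,\mathcal D(u_i)+\lambda_i^{-k}.$$

Thus $\mathcal D(u_i)$ is negligible. Apply Proposition 4.1 with $O'=O_+$. The set $Z$ meets $K$ and is contained in $F$. Since $F$ is compact and $Z$ is closed in $\{\phi>0\}$, the function $\phi$ attains its maximum on $Z$. This contradicts the maximum principle. ∎

### 4.2. Propagation of information: proof of Theorem 1.2

**Step 1: the geometry.** We claim that, for some $T_0$, no relatively closed set $Z\subset(-T_0,T_0)\times(\mathcal M\setminus\omega)$ obeys the maximum principle and meets $\{t=0\}$.

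Otherwise, let $T_0\to\infty$ and take a local Hausdorff limit. We obtain a nonempty closed set $Z\subset\mathbb R\times(\mathcal M\setminus\omega)$. It still obeys the maximum principle. Indeed, a maximum can be made strict by subtracting a quartic term, strict maxima persist under Hausdorff convergence, and mean pseudoconvexity is an open condition.

Let $Y$ be the closure of the projection of $Z$ to $\mathcal M$. Suppose that a function $\phi_0(x)$ has a local maximum on $Y$ at $x_0$, that $d\phi_0(x_0)\ne0$, and that $\operatorname{div}(\nabla\phi_0/|\nabla\phi_0|)>0$ there. We may assume that the maximum is strict. Take $(t_1,x_1)\in Z$ with $x_1$ very close to $x_0$. For small $\epsilon>0$, the function

$$\phi_0(x)-\epsilon\sqrt{1+(t-t_1)^2}$$

has a local maximum on $Z$ at a point with $x$ near $x_0$, and it is mean pseudoconvex there. This is impossible.

So no such $\phi_0$ exists. Since a barrier has nonnegative normal speed at a first contact with a fixed set, the constant family $t\mapsto Y$ is a weak set flow for mean curvature flow in the sense of [HW].

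By the containment theorem of [HW], $Y$ lies at all times in the level set flow of $\mathcal M\setminus\omega$. By [Whi, Theorem 11.1], the level set flow of a compact strictly mean convex domain either becomes empty or converges to a subset bounded by closed stable minimal hypersurfaces. Both alternatives are excluded, and the claim follows.

**Step 2: high frequencies.** For almost every $V$ there is $N$ such that, for large $\lambda$, all solutions with frequencies in $[\lambda,2\lambda]$ satisfy

$$\|u(0)\|\le\lambda^N\|u\|_{L^2((-T_0,T_0)\times\omega)}. \tag{4.1}$$

Otherwise there is a sequence of such solutions, with $\|u_\lambda(t)\|=1$ for all $t$, whose observation is negligible. Cut them off in time outside $[-T_0,T_0]$ and apply Proposition 4.1. The resulting set $Z$ avoids $(-T_0,T_0)\times\omega$. It meets $\{t=0\}$ because $\mathcal M$ is compact. This contradicts Step 1. Negative frequencies follow by complex conjugation.

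**Step 3: low frequencies.** We use the compactness argument of [BLR]. Let $\mathcal E^k$ be the Sobolev scale of Cauchy data defined by the spatial part of $P$, with $\mathcal E^0=L^2\times H^{-1}$.

Decompose a solution with data $\mathbf u_0$ into low frequencies and Littlewood–Paley pieces to which (4.1) applies. Each piece equals a convolution of $u$ in time with a kernel supported in $[-1,1]$, up to $O(\lambda^{-\infty})\|\mathbf u_0\|_{\mathcal E^{-k}}$ for any $k$. Summing and translating in time, we obtain, with $T=2T_0+2$,

$$\|\mathbf u_0\|_{\mathcal E^{-N-1}}\le C\|u\|_{L^2((0,T)\times\omega)}+C\|\mathbf u_0\|_{\mathcal E^{-N-2}}. \tag{4.2}$$

The same decomposition shows that data with zero observation belong to every $\mathcal E^k$. By (4.2) they form a finite dimensional space, and this space is invariant under $\partial_t$. If it were nonzero, some eigenfunction would vanish on $\omega$, which elliptic unique continuation forbids.

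A weak compactness argument now removes the last term of (4.2). Splitting the data at frequency $\mu$ gives (1.1) with $\mu^{N+1}$ in place of $e^{C\mu}$. ∎

## 5. The lower bounds

In this section $V\in L^\infty$ is arbitrary. Let $(\lambda_j^2,\varphi_j)$ be the eigenpairs of the spatial part of $P$, and let

$$\mathcal S_\lambda=\operatorname{span}\{e^{-i\lambda_jt}\varphi_j:\ \lambda\le\lambda_j\le2\lambda\}.$$

Weyl's law holds for piecewise smooth coefficients by Dirichlet–Neumann bracketing. It gives $\dim\mathcal S_\lambda\sim d_\lambda\operatorname{vol}\mathcal M$, where $d_\lambda=(2\pi)^{-n}|\mathbb B^n|(2^n-1)\lambda^n$.

### 5.1. Counting the visible modes

**Proposition 5.1.** *Let $K\subset\mathbb R\times\mathcal M$ be compact and $\eta>0$. There is $c_0>0$ such that, for large $\lambda$,*

$$\|(u,\nabla_{t,x}u)\|_{L^2(K)}\le e^{-c_0\lambda}\|u(0)\|$$

*on a subspace of $\mathcal S_\lambda$ of codimension at most $d_\lambda(\operatorname{Cap}K+\eta)$.*

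*Proof.* Let $\psi$ be a competitor in the definition of $\operatorname{Cap}K$, supported in $t_-<t<t_+$. Put

$$\Phi(t)=\int_{\mathcal M}\int(\dot\psi)_+\,d\theta\,d\mathrm{vol}.$$

Fix a small $\eta'>0$, and let $\tau=\epsilon\lambda$ with $\epsilon>0$ to be chosen.

The vector $\mathbf u=(\partial_tu,\sqrt c\,\nabla_gu,u)$ solves $i\partial_t\mathbf u=(\mathcal A+\mathcal W)\mathbf u$. Here $\mathcal W$ is a bounded multiplication operator, and

$$\mathcal A(p,q,u)=i\big(\operatorname{div}_g(\sqrt c\,q),\ \sqrt c\,\nabla_gp,\ 0\big).$$

The operator $\mathcal A$ is self-adjoint in $L^2(d\mathrm{vol}_g)$ on the domain $p\in H_0^1$, $\operatorname{div}_g(\sqrt c\,q)\in L^2$. Multiplication by smooth functions preserves this domain. So $\mathbf v=e^{\tau\psi}\mathbf u$ satisfies

$$\frac d{dt}\|\mathbf v\|^2=2\tau\langle B_t\mathbf v,\mathbf v\rangle+O(\|\mathbf v\|^2), \tag{5.1}$$

where

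$$B_t(p,q,u)=\partial_t\psi\,(p,q,u)-\sqrt c\,(\nabla_g\psi\cdot q,\ p\nabla_g\psi,\ 0).$$

**Step 1: a Szegő limit.** Let $\Pi=\mathbf 1_{[1,2]}(\mathcal A/\lambda)$. For $f\in C_0^\infty((0,\infty))$, the operator $f(\mathcal A/\lambda)$ is expressed through functions of $-\operatorname{div}_g(c\nabla_g)$. By finite speed of propagation, it is a semiclassical pseudodifferential operator in $\mathcal M_0$. Its principal symbol is $f(|\xi|_x)$ times the projection onto $(1,-\xi/|\xi|_g,0)$. The compression of $B_t$ to this line is $\dot\psi$.

Comparing the resulting local Weyl law with the global one shows that small neighborhoods of $S\cup\partial\mathcal M$ carry a small fraction of $\operatorname{tr}\Pi$. The traces of the powers of $\Pi B_t\Pi$ are therefore given to leading order by the symbols. Polynomial approximation yields, uniformly in $t$,

$$\operatorname{tr}(\Pi B_t\Pi)_+=d_\lambda(\Phi(t)+o(1)). \tag{5.2}$$

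**Step 2: the weighted space.** Let $\Pi_t$ be the orthogonal projector onto $\{e^{\tau\psi(t)}\mathbf u(t):u\in\mathcal S_\lambda\}$. This space is invariant under

$$e^{\tau\psi}(\mathcal A+\mathcal W)e^{-\tau\psi}=\mathcal A+O(\tau),$$

with eigenvalues $\lambda_j\in[\lambda,2\lambda]$. The resolvent identity gives

$$\operatorname{tr}\big(\Pi_tf(\mathcal A/\lambda)\big)=\sum_{\lambda\le\lambda_j\le2\lambda}f(\lambda_j/\lambda)+O(\epsilon d_\lambda)$$

for $f(x)=(x-\zeta)^{-1}$ with $\zeta\notin\mathbb R$ and $\epsilon$ small.

These functions span a dense subspace of $C_0(\mathbb R)$. Apply the formula to approximations of a continuous $f$ with $0\le f\le\mathbf 1_{[1,2]}$ that equals $1$ on most of $[1,2]$. It follows that $\operatorname{tr}(\Pi_t\Pi)/\dim\mathcal S_\lambda$ is as close to $1$ as we wish, for $\epsilon$ small and $\lambda$ large.

The two projectors have asymptotically equal ranks. So $\Pi_t-\Pi$ has trace norm at most a small multiple of $d_\lambda$. By (5.2), we can fix $\epsilon$ such that

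$$\operatorname{tr}(\Pi_tB_t\Pi_t)_+\le d_\lambda(\Phi(t)+\eta'). \tag{5.3}$$

**Step 3: the determinant.** Consider on $\mathcal S_\lambda$ the Hermitian forms

$$G_t(u)=\|\mathbf v(t)\|^2+\int_{t_-}^t\|\mathbf v(t')\|^2dt'.$$

In a basis that is orthonormal for $\|\mathbf v(t)\|^2$ we have $0\le G_t^{-1}\le1$. So (5.1) and (5.3) give

$$\frac d{dt}\log\det G_t=\operatorname{tr}(G_t^{-1}\partial_tG_t)\le2\tau d_\lambda(\Phi(t)+\eta')+O(d_\lambda).$$

All eigenvalues of $G_{t_+}$ relative to $G_{t_-}$ are at least $e^{-C}$, because $\psi$ vanishes at $t_\pm$. The number of those exceeding $e^{2\tau(1-\eta')}$ is therefore at most

$$\frac{d_\lambda}{1-\eta'}\Big(\int\Phi\,dt+C\eta'\Big).$$

On the span of the other eigenvectors, since $\psi=1$ on $K$,

$$e^{2\tau}\|\mathbf u\|_{L^2(K)}^2\le G_{t_+}(u)\le C\lambda^2e^{2\tau(1-\eta')}\|u(0)\|^2.$$

Choosing $\psi$ nearly optimal and then $\eta'$ small proves the proposition. ∎

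*Proof of Theorem 1.3.* For $K=[0,T]\times\overline\omega$ and small $\eta$, the subspace of Proposition 5.1 is nonzero. This proves the first assertion.

For the second, take $\psi=\vartheta(t)\psi_1(x)$. Here $\vartheta$ increases to $1$ just before $0$ and decreases to $0$ just after $T$, and $\psi_1$ is a smoothing of $\mathbf 1_{\mathcal M\setminus A}$. In the limit,

$$\operatorname{Cap}K\le\operatorname{vol}(\mathcal M\setminus A)+b_nT\operatorname{area}(\partial A).$$

Under (1.2), this is less than $\operatorname{vol}\mathcal M$. ∎

### 5.2. Proof of Theorem 1.1(b)

Let $z_0$ be the given point. We construct $u_\lambda$ supported in a small ball $B'\subset F$ around $z_0$, so we may change the data outside $B'$. We thus assume that $\mathcal M$ is closed, that $S=\emptyset$, that $\phi$ is defined everywhere with $0$ as a regular value, and that $D_0=\{\phi>0\}$ is bounded.

**Step 1: a smaller domain with smaller flux.** Take $\chi\ge0$ supported very near $z_0$, with $\chi(z_0)>0$. For small $a$, put $\phi_a=\phi-a\chi$ and $D_a=\{\phi_a>0\}$. Let

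$$\mathcal I(a)=\iint\delta_0(\phi_a)(\dot\phi_a)_+\,d\theta\,dz,\qquad dz=dt\,d\mathrm{vol}.$$

This is the integral, over all rays, of the number of transversal entries into $D_a$.

If $G$ is a smooth increasing approximation of the Heaviside function, $\mathcal I(a)$ is the limit of $\iint G'(\phi_a)(\dot\phi_a)_+$. Differentiate in $a$ and integrate by parts along the rays, whose flow preserves $d\theta\,dz$. We find

$$\mathcal I'(a)=\int\delta_0(\phi_a)\,\chi\,\mathcal H_{\phi_a}\,dz<0.$$

Fix a small $a>0$, and define $\eta>0$ by $\mathcal I(a)=\mathcal I(0)-4\eta$.

**Step 2: many tuples are large on $D_0$.** Choose times $t_0<\dots<t_m$ with $\overline{D_0}\subset\{t_0<t<t_m\}$. We may assume that the slices of $\partial D_0$ and $\partial D_a$ at these times have zero volume. Write $D(t)$ for the slice of $D$ at time $t$.

Let $R_k$ be the measure of the rays that meet $D_0$ during $(t_k,t_{k+1})$. Then $R_k-\operatorname{vol}D_0(t_k)$ measures those among them that are outside $D_0$ at time $t_k$. By Fatou's lemma, a fine enough partition satisfies

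$$\sum_k\big(R_k-\operatorname{vol}D_0(t_k)\big)\ge\mathcal I(0)-\eta. \tag{5.4}$$

We consider tuples $(u_k)_{0\le k<m}\in\mathcal S_\lambda^m$. On $\mathcal S_\lambda$, the bounded potential changes the evolution by $o(1)$ in norm, by Duhamel's formula. So for $\zeta\in C_0^\infty(D_0)$, Egorov's theorem shows that the form $\int_{t_k}^{t_{k+1}}\|\zeta u_k\|^2dt$ has as principal symbol the integral of $\zeta^2$ along the ray.

Take $\zeta=1$ on a large compact subset of $D_0$, and apply the Szegő limit theorem as in (5.2). We obtain a subspace of dimension at least $d_\lambda(\sum R_k-\eta)$ on which

$$\sum_k\int_{t_k}^{t_{k+1}}\|\zeta u_k\|^2dt\ge c_0\sum_k\|u_k(0)\|^2. \tag{5.5}$$

**Step 3: imposing smallness and matching.** For small $\rho>0$, let

$$K_k=\overline{D_a}\cap\{t_k-\rho\le t\le t_{k+1}+\rho\},\qquad K_k'=(\overline{D_0}\setminus D_a)\cap\{|t-t_k|\le\rho\}.$$

For $K_k$, use as competitor a time cutoff times a smoothing of $\mathbf 1_{D_a}$. For $K_k'$, use a time cutoff times a function of $x$. As $\rho\to0$, we get

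$$\sum_k\operatorname{Cap}K_k\le\sum_k\operatorname{vol}D_a(t_k)+\mathcal I(a)+o(1),$$

$$\operatorname{Cap}K_k'\le\operatorname{vol}D_0(t_k)-\operatorname{vol}D_a(t_k)+o(1).$$

Apply Proposition 5.1 to $u_k$ on $K_k$, and to $u_k-u_{k-1}$ on $K_k'$ for $0<k<m$. These functions and their gradients are exponentially small on a subspace of codimension at most

$$d_\lambda\Big(\sum_k\operatorname{vol}D_0(t_k)+\mathcal I(a)+\eta\Big)\le d_\lambda\Big(\sum_kR_k-2\eta\Big),$$

where we used (5.4). This subspace meets that of Step 2 nontrivially. Choose a tuple in the intersection with $\sum\|u_k(0)\|^2=1$.

**Step 4: gluing.** Let $(\vartheta_k(t))$ be a partition of unity near $\overline{D_0}$ whose transitions take place in the intervals $|t-t_k|<\rho$. Let $\zeta_1\in C_0^\infty(B')$ equal $1$ near $\operatorname{supp}\chi$. Set

$$u_\lambda=\zeta_1\sum_k\vartheta_ku_k .$$

This function is bounded in $L^2$ and vanishes outside $F$.

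In $D_0$, the commutators of $P$ with the $\vartheta_k$ act on the differences $u_k-u_{k-1}$ near $t_k$, which are exponentially small. The commutator with $\zeta_1$ is supported where $D_0$ and $D_a$ coincide, and there the $u_k$ themselves are exponentially small. Hence $\mathcal D(u_\lambda)\le e^{-c_0\lambda}$.

Finally, by (5.5) and the same smallness properties, $\|u_\lambda\|_{L^2(K)}\ge c_0$ for $K=\operatorname{supp}\zeta\cap\operatorname{supp}\chi$. Since $M_\lambda u_\lambda=u_\lambda+O(\lambda^{-\infty})$, normalizing $u_\lambda$ completes the proof. ∎

## Appendix A. A lemma on Gaussian matrices

Let $T=T_0+\sum\mathsf g_jT_j$, where the $T_j$ are self-adjoint $d\times d$ matrices. Put $\sigma(T)^2=\|\sum_{j\ge1}T_j^2\|$, and define $\mathsf v(T)$ from the random part as in Section 3.4. Let

$$T_{\rm free}=T_0\otimes1+\sum_{j\ge1}T_j\otimes(l_j+l_j^*),$$

where the $l_j$ are the creation operators on the full Fock space, so that $l_i^*l_j=\delta_{ij}$. By [BBvH, Theorem 2.1], with probability at least $1-e^{-y^2}$ the spectrum of $T$ lies within distance

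$$C\big(\mathsf v(T)^{1/2}\sigma(T)^{1/2}(\log d)^{3/4}+\mathsf v(T)\,y\big) \tag{A.1}$$

of the spectrum of $T_{\rm free}$. The constant $C$ is universal.

**Lemma A.1.** *Let $X=\Pi X\Pi$ be centered Gaussian operators depending on $h$, where $\Pi$ is a deterministic projector of rank at most $h^{-C}$. Let $\mathcal B$ be deterministic and bounded. Suppose that, for fixed $\alpha_1>\alpha_2>0$ and $c_1>0$,*

$$\alpha_1\mathcal B^*\mathcal B-o(1)\le\mathbb EX^*X\le C,\qquad\mathbb EXX^*\le\alpha_2,\qquad\mathsf v(X)\le h^{c_1}.$$

*Then for small $h$, with probability at least $1-2\exp(-h^{-c_1})$, every $\varphi$ satisfies*

$$\|\varphi\|\le C\big(\|X\varphi\|+\|\varphi-\mathcal B\varphi\|\big).$$

*Proof.* Let $\mathcal U$ be the spectral subspace of $|1-\mathcal B|$ for the interval $[0,\epsilon]$. Write $X'=X_{|\mathcal U}=\sum\mathsf g_jX_j$. For small $\epsilon$ and $h$ we have $\sum X_j^*X_j\ge\alpha_3$ on $\mathcal U$, with a fixed $\alpha_3>\alpha_2$. In particular $\dim\mathcal U\le\operatorname{rank}\Pi$.

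The relation $l_i^*l_j=\delta_{ij}$ shows that $\sum X_j\otimes l_j$ is bounded below by $\sqrt{\alpha_3}$, and that $\sum X_j\otimes l_j^*$ has norm at most $\sqrt{\alpha_2}$. Their sum $X'_{\rm free}$ is therefore uniformly bounded, and bounded below by $\sqrt{\alpha_3}-\sqrt{\alpha_2}$.

On $\mathcal U\oplus\operatorname{ran}\Pi$, consider

$$T=\begin{pmatrix}0&X'^*\\X'&1\end{pmatrix}.$$

The Schur complement of $T_{\rm free}$ is $-(X'_{\rm free})^*X'_{\rm free}$, so $T_{\rm free}^{-1}$ is uniformly bounded. With $y=h^{-c_1/2}$, the distance (A.1) tends to $0$. Hence $\|T^{-1}\|\le C$ outside an event of probability at most $\exp(-h^{-c_1})$. Since $T(\varphi,0)=(0,X\varphi)$, we get $\|\varphi\|\le C\|X\varphi\|$ on $\mathcal U$.

The same theorem, applied to the self-adjoint dilation of $X$, gives $\|X\|\le C$ with the same probability. Finally, the distance from any $\varphi$ to $\mathcal U$ is at most $\epsilon^{-1}\|\varphi-\mathcal B\varphi\|$. The lemma follows. ∎
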